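# Smoothness of optimal transport on Ma–Trudinger–Wang manifolds with conjugate cut points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that optimal maps between smooth positive densities on a closed Riemannian manifold avoid the cut locus and are smooth diffeomorphisms, provided the manifold satisfies the weak Ma–Trudinger–Wang (MTW) condition and either has cross-curvature bounded below or has no conjugate point of one specific degenerate type. This covers every nonnegatively cross-curved manifold. In dimensions two and three no extra hypothesis is needed, so weak MTW characterizes smoothness of optimal transport there.

## 1. Introduction

Let $M$ be a smooth closed connected Riemannian manifold of dimension $n\ge2$, and let $c=d^2/2$. Write $I(x)\subset T_xM$ for the open injectivity domain, $\mathcal I\subset TM$ for the union of these domains, and $\mathcal G=\overline{\mathcal I}$ for the compact set of minimizing vectors. For $z=(x,p)\in\mathcal I$ put
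$$A(z)=-\nabla_x^2c(x,y)\big|_{y=\exp_xp},\qquad \mathfrak S_z(\xi,\eta)=\frac{d^2}{ds^2}\Big|_{s=0}A(x,p+s\eta)(\xi,\xi).$$
Up to a positive factor, $\mathfrak S$ is the cross-curvature. The weak condition of [MTW, TW] is
$$\mathfrak S(\xi,\eta)\ge0\quad\text{whenever }\xi\perp\eta.\tag{MTW}$$

Costs satisfying this condition, such as those constructed by Nguyen [N], are sought because they should have smooth optimal maps. On a closed manifold the cost is singular at the cut locus, and the basic question is whether (MTW) gives smoothness nonetheless.

### Previous results

The optimal map exists and is unique [Mc]. Loeper [L1] showed that (MTW) is necessary for its continuity, even for smooth positive densities; see also [V, Ch. 12] and [FRV]. Loeper and Villani [LV] discussed the conjecture that a strict MTW condition implies regularity, and proved it for manifolds without conjugate cut points.

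Smoothness is known for particular geometries, notably flat tori [CE], spheres and their quotients [L2, KM], nearly spherical manifolds [D, GY], and products of round spheres [FKM].

The strongest general results are two theorems from 2026. Both assume only (MTW).

* **[O1]** Every $I(x)$ is convex.
* **[O2]** Optimal maps between probability densities with fixed positive upper and lower bounds are homeomorphisms, and satisfy a common Hölder estimate.

These theorems do not assert that the map avoids the cut locus. They leave open the possibility that a point is sent to a conjugate point along a unique minimizing geodesic. The potential then fails to be $C^{1,1}$.

### New results

Call $(x,p)\in\mathcal G$ **exceptional** if all of the following hold:

1. $p$ is the only minimizing vector from $x$ to $\exp_xp$;
2. $K=\ker d_p\exp_x$ satisfies $2\le\dim K\le n-2$;
3. some nonzero $\eta\in K$ satisfies $\operatorname{dist}(p+s\eta,I(x))=o(s^2)$ as $s\to0$.

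**Theorem A.** *Suppose that $M$ satisfies (MTW) and one of the following:*

*(i) $\mathfrak S(\xi,\eta)\ge-C|\xi|^2|\eta|^2$ on $\mathcal I$ for all $\xi,\eta$, with some constant $C$;*

*(ii) $M$ has no exceptional vector.*

*Then the optimal map $T$ between any two smooth positive probability densities $f_0,f_1$ is a $C^\infty$ diffeomorphism. Its Lipschitz constant is bounded above, and the distance from its graph to the cut locus is bounded below, by positive constants depending only on $M$ and $\|\log f_i\|_{C^2}$.*

Condition 2 is impossible for $n\le3$. Together with Loeper's theorem, this gives a characterization.

**Corollary B.** *A closed connected manifold of dimension $2$ or $3$ satisfies (MTW) if and only if all optimal maps between smooth positive densities are smooth diffeomorphisms.*

**Corollary C.** *In every dimension, the conclusion of Theorem A holds for:*

* *all nonnegatively cross-curved manifolds, that is, those with $\mathfrak S\ge0$;*
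* *all manifolds satisfying $\mathrm{MTW}(K_0,C_0)$ with $K_0\ge0$ and $C_0<\infty$, that is, $\mathfrak S\ge K_0|\xi|^2|\eta|^2-C_0|\langle\xi,\eta\rangle||\xi||\eta|$;*
* *all (MTW) manifolds with uniformly convex injectivity domains.*

I do not settle the case in which $n\ge4$, the cross-curvature is unbounded below, and an exceptional vector exists. I know no (MTW) manifold of this kind.

### Method

Delanoë [D] and Ge–Ye [GY] bounded the Jacobian of the exponential map from below on nearly spherical manifolds. We obtain such a bound without any pinching. We treat the graph of $T$ as a Riemannian manifold, as in [KMW]. Its weighted Laplacian splits along the two endpoint fibrations of the space of geodesics (Lemma 1). A conjugate point can therefore be excluded by a matrix function that is almost concave along both fibrations (Lemma 4). Most of the work is the construction of this function. The theorems [O1, O2] are used only in case (ii).

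## 2. The linearized operator

For $z=(x,p)\in TM$, let $y=\exp_xp$ and let $q\in T_yM$ be the initial velocity of the reversed geodesic. Both $(x,p)$ and $(y,q)$ parametrize $TM$. Derivatives in $p$ are taken at fixed $x$, and derivatives in $q$ at fixed $y$. Every statement below has a counterpart under reversal.

We use three standard facts. A minimizing vector lies in $\mathcal I$ exactly when it is unique and nonconjugate. Semiconcavity of $c$ gives $A\ge-C$. Finally, by the first variation formula:

**(F)** If $x$ minimizes $u+c(\cdot,y)$, then every minimizing vector from $x$ to $y$ is a subgradient of $u$ at $x$.

A **classical solution** is a smooth function $u$ such that $\Sigma=\{(x,\nabla u(x))\}\subset\mathcal I$ and $T=\exp\nabla u$ is a diffeomorphism carrying $f_0$ to $f_1$. By (F), $u+c(\cdot,y)$ is minimized at $T^{-1}y$, so $T$ is optimal. The function $v(y)=-\min(u+c(\cdot,y))$ is smooth, and $\nabla v=q$ on $\Sigma$.

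Put $J=-\nabla_x\nabla_yc$. Then
$$W:=\nabla^2u-A(x,p)=J\,dT>0,\qquad \bar W:=\nabla^2v-A(y,q)=J^{\mathsf T}dT^{-1}>0.$$
These define the same metric on $\Sigma$. Set $G=1+|\nabla^2u|+|\nabla^2v|$. Since both Hessians are bounded below,
$$W,\bar W\le CG,\qquad \Delta u+\Delta v\ge G-C.$$
The linearization in $u$ of $\log(f_1(T)\det dT/f_0)$ is
$$L\varphi=f_0^{-1}\operatorname{div}(f_0W^{-1}\nabla\varphi).$$

**Lemma 1.** *Suppose $|\nabla\log f_i|\le\Lambda$. If $\Phi$ is smooth on an open subset of $TM$, then its restriction to $\Sigma$ satisfies*
$$L\Phi=\operatorname{tr}(\Phi_{pp}\nabla^2u)+\operatorname{tr}(\Phi_{qq}\nabla^2v)+O(\|\Phi\|_{C^2}).$$
*The implied constant depends only on $M$ and $\Lambda$.*

*Proof.* On $\mathcal I$, regard $\Phi$ as a function of $(x,y)$. Then $\Phi_x=J\Phi_q$ and $\Phi_y=J^{\mathsf T}\Phi_p$. Since $W$ is symmetric,
$$W^{-1}\nabla(\Phi|_\Sigma)=W^{-1}(\Phi_x+dT^{\mathsf T}\Phi_y)=\Phi_p+dT^{-1}\Phi_q.$$
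As $T$ carries $f_0$ to $f_1$, it follows that
$$L\Phi=f_0^{-1}\operatorname{div}\big(f_0\Phi_p(x,\nabla u)\big)+f_1^{-1}\operatorname{div}\big(f_1\Phi_q(y,\nabla v)\big).$$
Expand the two divergences. ∎

No singular coefficient survives in this formula. In particular, since $c=|p|^2/2=|q|^2/2$ on $\Sigma$,
$$Lc\ge G-C.\tag{1}$$

Sections 3–5 prove the main estimate.

**Proposition 2.** *Under the hypotheses of Theorem A, the graphs $\Sigma$ of all classical solutions with $|\nabla\log f_i|\le\Lambda$ lie in one compact set of nonconjugate vectors.*

## 3. Local structure at a conjugate vector

Let $z_0=(x_0,p_0)\in\mathcal G$ be conjugate with multiplicity $k\ge1$. Fix charts near $x_0$ and $y_0$, and regard $p,q$ as covectors.

Near the midpoint of the geodesic, $m\mapsto d(x,m)^2+d(m,y)^2$ is smooth. Its critical points correspond to geodesics near $z_0$. At $z_0$ its Hessian is nonnegative, with nullity $k$. Minimizing over $n-k$ coordinates complementary to the kernel gives a smooth function $F(x,y,t)$, with $t\in\mathbb R^k$ and $t=0$ at $z_0$.

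A neighborhood of $z_0$ in $TM$ is thus identified with $\{F_t=0\}$, and $p=-F_x$, $q=-F_y$ there. Define
$$N=F_{tt},\qquad D=F_{ttt},\qquad P=F_{tttt}(z_0),\qquad E=F_{tx}.$$
The multiplicity of a nearby vector is the nullity of $N$. The matrices $F_{tx}$ and $F_{ty}$ have rank $k$, because the two half geodesics are nonconjugate. Since $(x,p)$ are coordinates, the matrix
$$\mathcal M=\begin{pmatrix}F_{xy}&F_{xt}\\F_{ty}&F_{tt}\end{pmatrix}$$
is invertible.

For $z\in\mathcal G$, the point $t$ minimizes $F(x,y,\cdot)$. Taylor's formula then gives
$$N\ge0,\qquad |D|^2\le C|N|\qquad\text{on }\mathcal G.\tag{2}$$
In particular $D(z_0)=0$ and $P(\theta):=P(\theta,\theta,\theta,\theta)\ge0$.

**Radial shortening.** At $z_0$ put $X=\ker F_{tx}$ and $Y=\ker F_{ty}$. Invertibility of $\mathcal M$ shows that $\langle\xi,\bar\xi\rangle:=-F_{xy}(\xi,\bar\xi)$ is a nondegenerate pairing of $X$ with $Y$. Define linear maps into the symmetric $k\times k$ matrices by
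$$\alpha=F_{ttx}(z_0)|_X,\qquad\beta=F_{tty}(z_0)|_Y.$$

The function $F-|F_x|^2/2$ vanishes on $\{F_t=0\}$, so it is a smooth combination of the components of $F_t$. Hence $|F_x(x_0,y_0,t)|^2=|p_0|^2+O(|t|^3)$. The terms of order one and two show that the vector $p_0^\sharp$ dual to $p_0$ lies in $X$, and that $\alpha(p_0^\sharp)(\theta,\theta)=|F_{xt}\theta|^2$. Thus
$$\alpha(p_0^\sharp)>0,\qquad\beta(q_0^\sharp)>0.\tag{3}$$

For $z\in\mathcal G$, the shortened vector $z^\sigma=(x,(1-\sigma)p)$ lies in $\mathcal I$. At $z_0$, the derivative of $N(z^\sigma)$ in $\sigma$ is $\beta(q_0^\sharp)$. So, for $z\in\mathcal G$ near $z_0$ and small $\sigma\ge|N(z)|$,
$$C^{-1}\sigma I\le N(z^\sigma)\le C\sigma I.\tag{4}$$

**Fibre derivatives.** Subscripts $\eta,\zeta,e$ denote derivatives in $p$ in the indicated constant directions. For $\tau\in\mathbb R^k$ let $e_\tau=-E^{\mathsf T}\tau$. In this direction $(dy,dt-\tau)=-\mathcal M^{-1}(0,N\tau)$. Consequently $K=\{e_\tau(z_0)\}$ is the kernel of $d_{p_0}\exp_{x_0}$, and
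$$N_{e_\tau}=D(\tau,\cdot,\cdot)+(\text{a linear function of }N\text{ with smooth coefficients}).\tag{5}$$

On $\mathcal I$ we have
$$A=R+E^{\mathsf T}N^{-1}E,\tag{6}$$
where $R$ is smooth near $z_0$. Differentiate twice and put $\theta=N^{-1}E\xi$. This gives
$$N_{\eta\eta}(\theta,\theta)=-\mathfrak S(\xi,\eta)+2\big|N^{-1/2}(E_\eta\xi-N_\eta\theta)\big|^2+2\theta\cdot E_{\eta\eta}\xi+R_{\eta\eta}(\xi,\xi).\tag{7}$$

**Lemma 3.** *For $z\in\mathcal G$ near $z_0$ and $|\eta|=1$, the inequality*
$$N_{\eta\eta}\le C(|N|+|N_\eta|)\,I$$
*holds in each of the following cases:*

*(a) for all $\eta$, under hypothesis (i);*

*(b) for $\eta$ at angle at least $\kappa>0$ from $K$, under (MTW), with $C$ and the neighborhood depending on $\kappa$;*

*(c) for all $\eta$, under (MTW), if $k=1$ and $n\ge3$.*

*Proof.* It suffices to show $N_{\eta\eta}\le C\sigma I$ for small $\sigma>|N|+|N_\eta|$. We may do this at $z^\sigma$, where (4) holds and $N_\eta=O(\sigma)$.

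Given a unit vector $\theta$, choose $\xi=O(\sigma)$ with $E\xi=N\theta$. In case (b) we can also require $\xi\cdot\eta=0$. Then (7) proves (a) and (b).

In case (c), $N$ is a scalar and we take $\theta=1$. By (b), after rescaling we may assume that $\eta$ is close to $e_1(z_0)$.

Since $\dim Y\ge2$, the map $\beta$ has a kernel. Choose $\xi_*\in X$ with $\alpha(\xi_*)=1$ that does not annihilate $\ker\beta$. Then choose $\bar\xi_*\in Y$ with $\beta(\bar\xi_*)=1$ and $\langle\xi_*,\bar\xi_*\rangle=1$. For $\eta_*=-F_{xy}\bar\xi_*$ we have, at $z_0$,
$$N_{\eta_*}=E_{e_1}\xi_*=\xi_*\cdot\eta_*=1.$$
At $z^\sigma$, replace $\xi_*$ by its projection onto $\ker E$. For small $a$ put
$$\xi^a=\frac{NE^{\mathsf T}}{|E|^2}+a\xi_*,\qquad \eta^a=\eta+\frac{aE_\eta\xi_*}{N_{\eta_*}-aE_{\eta_*}\xi_*}\,\eta_*.$$
Then $E\xi^a=N$ and $E_{\eta^a}\xi^a-N_{\eta^a}=O(\sigma)$.

The function $h(a)=\xi^a\cdot\eta^a$ has $-C\sigma\le h(0)<0$, small $h'(0)$, and $h''$ close to $2$. It therefore has small roots $a_-<0<a_+$ with $|a_-|a_+\le C\sigma$. At both roots, (MTW) and (7) give
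$$N_{\eta\eta}\le C\sigma+\ell a_\pm+Ca_\pm^2,$$
with the same number $\ell$. Average these inequalities with the weights that give $a_\pm$ mean zero. The mean of $a_\pm^2$ is then $|a_-|a_+$, which proves (c). ∎

## 4. The maximum principle

Suppose Proposition 2 fails. Then there are classical solutions $u_j$, with a common bound $\Lambda$, whose graphs $\Sigma_j$ converge in the Hausdorff sense to a set $\Sigma_\infty\subset\mathcal G$ containing a conjugate vector.

Let $k$ be the largest multiplicity on $\Sigma_\infty$, and let $Z\subset\Sigma_\infty$ be the compact set where it is attained. Choose $z_0\in Z$ maximizing $|p|$. We keep this setting through Section 5.

A **barrier** is a smooth symmetric $k\times k$ matrix function $B$ near $z_0$, with $B(z_0)=0$, such that on $\mathcal G$
$$B\ge N,\qquad B_{\eta\eta}\le C(|B|+|B_\eta|)\,I\quad\text{for }|\eta|=1.\tag{8}$$
The second inequality is required both for derivatives in $p$ and for derivatives in $q$.

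**Lemma 4.** *There is no barrier at $z_0$.*

*Proof.* Suppose $B$ is a barrier on a small closed coordinate ball $U$ about $z_0$. Put
$$\Psi_\sigma=\log\det(I+B/\sigma),\qquad\psi=\tfrac12|p|^2-\tfrac12|p_0|^2-\varepsilon|z-z_0|^2.$$
For a small fixed $\varepsilon>0$, Lemma 1 and (1) give $L\psi\ge G/2-C$ on $\Sigma_j\cap U$. On $Z\cap U$ we have $\psi\le-\varepsilon|z-z_0|^2$. Also, (6) and $\nabla^2u_j>A$ give
$$CG\ge1/|N|\qquad\text{on }\Sigma_j\cap U.\tag{9}$$

We claim that
$$L\Psi_\sigma\le C_1G\quad\text{at points of }\Sigma_j\cap U\text{ where }|B|\le\sigma,\tag{10}$$
with $C_1$ independent of $j$ and $\sigma$.

Let $\Gamma=\sum_{a,b}|d(B_{ab}|_{\Sigma_j})|_W^2$. Let $\eta_i$ be orthonormal eigenvectors of $\nabla^2u_j$, with eigenvalues $\lambda_i\ge-C$. By the chain rule, $\lambda_iB_{\eta_i}$ differs by $O(1)$ from the derivative of $B|_{\Sigma_j}$ in the direction $\eta_i$. Since $W\le CG$,
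$$|\lambda_iB_{\eta_i}|\le C(1+\sqrt{\Gamma G}).$$
The same holds at the other endpoint. Lemma 1 and (8) therefore give, as matrices,
$$LB\le C(1+\sigma G+\sqrt{\Gamma G})\,I.$$
Using $\sigma I\le\sigma I+B\le2\sigma I$, we obtain
$$L\Psi_\sigma\le\frac C\sigma(1+\sigma G+\sqrt{\Gamma G})-\frac{\Gamma}{4\sigma^2}\le C\Big(G+\frac1\sigma\Big).$$
Since $|N|\le|B|\le\sigma$, (9) proves (10).

Now minimize $\Psi_\sigma-4C_1\psi$ over $\Sigma_j\cap U$. This function vanishes at $z_0\in\Sigma_\infty$. So, for fixed $\sigma$, the minimizers accumulate at a point $z_\sigma\in\Sigma_\infty\cap U$ with
$$0\le\Psi_\sigma(z_\sigma)\le4C_1\psi(z_\sigma).$$
Thus $B(z_\sigma)=O(\sigma)$. Every limit point of $z_\sigma$ as $\sigma\to0$ therefore lies in $Z$ and has $\psi\ge0$. Hence $z_\sigma\to z_0$, and the same inequality gives $B(z_\sigma)=o(\sigma)$.

Taking $\sigma$ small and then suitable large $j$, we find interior minimizers arbitrarily close to $z_0$ at which $|B|\le\sigma$. At these points
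$$0\le L(\Psi_\sigma-4C_1\psi)\le-C_1G+C.$$
This contradicts (9), because $N(z_0)=0$. ∎

By Lemma 3, $B=N$ is a barrier under hypothesis (i). This proves Proposition 2 in that case. Lemma 3 also excludes the case $k=1$, $n\ge3$.

## 5. Barriers under hypothesis (ii)

Two cases remain.

* **Case 1:** $k\ge2$, and $\alpha$ or $\beta$ is not injective. By (3), this forces $k\le n-2$.
* **Case 2:** $\alpha$ and $\beta$ are both injective. By (3), this includes $k=n-1$.

We construct a barrier in each case.

### 5.1. Uniqueness of the geodesic

**Lemma 5.** *The vector $p_0$ is the only minimizing vector from $x_0$ to $y_0$.*

*Proof.* By [O2], a subsequence of the optimal maps converges uniformly to a map $T$. The normalized potentials $u_j$ are uniformly semiconvex and Lipschitz, so we may assume that they converge uniformly to some $u$.

Every $(x,p)$ with $p\in\partial u(x)$ is a limit of points of $\Sigma_j$. To see this, minimize $x'\mapsto u_j(x')-p\cdot x'+C|x'-x|^2$ in a chart. Hence $|p|=d(x,Tx)$ for all $p\in\partial u(x)$. The convex set $\partial u(x)$ thus lies in a sphere, so it is a point.

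Finally, $x_0$ minimizes $u+c(\cdot,y_0)$, and (F) applies. ∎

All minimizing vectors with endpoints near $(x_0,y_0)$ are therefore near $z_0$. This gives a criterion for membership in $\mathcal I$.

**(M)** Fix any small $s_0>0$. A vector $z$ sufficiently near $z_0$ lies in $\mathcal I$ if $F(x,y,t+s)-F(x,y,t)$ is at least a positive multiple of $|s|^2$ for $|s|\le s_0$.

### 5.2. The fourth-order data

For $\tau,\theta\in\mathbb R^k$, define $\alpha^*\tau\in Y$ and $\beta^*\theta\in X$ by
$$\langle\xi,\alpha^*\tau\rangle=\alpha(\xi)(\tau,\tau),\qquad\langle\beta^*\theta,\bar\xi\rangle=\beta(\bar\xi)(\theta,\theta).$$
By (3), these vectors are nonzero when $\tau,\theta\neq0$. Put
$$\mu(\tau,\theta)=-\langle\beta^*\theta,\alpha^*\tau\rangle,\qquad Q(\tau,\theta)=P(\tau,\tau,\theta,\theta)-\mu(\tau,\theta).$$
Both are quadratic in each variable. We identify quadratic forms with symmetric matrices.

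Let $\mathcal H$ be the range of $dN(z_0)$. It contains $\alpha(X)$ and $\beta(Y)$, and so it contains
$$\mu(\tau,\cdot)=-\beta(\alpha^*\tau),\qquad\mu(\cdot,\theta)=-\alpha(\beta^*\theta).$$

Along the line $p_0+se_\tau(z_0)$ we have $y'(0)=0$ and $t'(0)=\tau$. Differentiating $F_t=0$ twice gives $y''(0)\in Y$. Differentiating $p=-F_x$ twice and pairing with $X$ gives $y''(0)=\alpha^*\tau$. Hence, at $z_0$,
$$N_{e_\tau e_\tau}(\theta,\theta)=Q(\tau,\theta),\qquad D_{e_\tau}=P(\tau,\cdot,\cdot,\cdot).\tag{11}$$
For derivatives in $q$, replace $Q(\tau,\theta)$ by $Q(\theta,\tau)$.

**Lemma 6.** *Let $\theta$ minimize $P(t)/24+H_*(t,t)/2$ on $\mathbb R^k$, where either $H_*=0$ or $P$ is positive definite. Let $\zeta\in T_{z_0}(TM)$ satisfy*
$$H:=dN(\zeta)>H_*+\tfrac12\mu(\theta,\cdot).$$
*Then, in the coordinates $(x,p)$,*
$$z(\varepsilon,r):=z_0+\varepsilon r\,e_\theta(z_0)+\varepsilon^2\zeta\in\mathcal I$$
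*for small $\varepsilon>0$ and all $|r|\le1$. Moreover $N(z(\varepsilon,r))=\varepsilon^2N^{(r)}+O(\varepsilon^3)$, where*
$$N^{(r)}=H+\tfrac12r^2Q(\theta,\cdot)\ge0.$$

*Proof.* The expansion follows from (11), and nonnegativity will follow from (2). By [O1], it suffices to prove membership for $r=\pm1$. Replacing $\theta$ by $-\theta$ if necessary, take $r=1$.

Then $(x,y)=(x_0,y_0)+O(\varepsilon^2)$ and $t=\varepsilon\theta+O(\varepsilon^2)$. Let $F_0=F(x_0,y_0,\cdot)-F(x_0,y_0,0)\ge0$. The expansion of $N$ gives
$$F_{tt}(x,y,t+s)-F_0''(t+s)=\varepsilon^2\big(H-\tfrac12\mu(\theta,\cdot)+O(\varepsilon+|s|)\big).$$
So there are $c_0,s_0>0$ such that, for $|s|\le s_0$,
$$F(x,y,t+s)-F(x,y,t)\ge\Big[F_0(t+s)-F_0(t)-F_0'(t)s+\tfrac{\varepsilon^2}2H_*(s,s)\Big]+2c_0\varepsilon^2|s|^2.$$
By (M), it remains to bound the bracket below by $-c_0\varepsilon^2|s|^2$.

Suppose first that $|s|\ge R_0\varepsilon$, with $R_0$ large. Under either hypothesis, $F_0(t+s)+\varepsilon^2H_*(s,s)/2\ge0$. The other two terms are $O(\varepsilon^2|s|^2/R_0)$.

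If $|s|\le R_0\varepsilon$, the bracket equals, up to $O(\varepsilon^3|s|^2)$, the increment of $P/24+\varepsilon^2H_*/2$ from its minimum point $\varepsilon\theta$ to $\varepsilon\theta+s$. This increment is nonnegative. ∎

**Lemma 7.** *If $H\in\mathcal H$ is positive definite and $H(\tau,\theta)=0$, then $Q(\tau,\theta)\le0$.*

*Proof.* Write $H=dN(\zeta)$. Lemma 6, with minimizer $0$ and $H_*=0$, shows that $z_0+\sigma\zeta\in\mathcal I$ for small $\sigma>0$. At this point $N=\sigma H+O(\sigma^2)$, and $N_{e_\tau}=O(\sigma)$ by (5).

Choose $\theta_\sigma\to\theta$ with $N(\theta_\sigma,\tau)=0$, and $\xi=O(\sigma)$ with $E\xi=N\theta_\sigma$. Then $\xi\cdot e_\tau=0$. Apply (7) and let $\sigma\to0$. ∎

Call $\tau\ne0$ **flat** if $P(\tau,\cdot,\cdot,\cdot)=0$ and either $Q(\tau,\cdot)=0$ or $Q(\cdot,\tau)=0$.

**Lemma 8.** *In Cases 1 and 2 there is no flat vector.*

*Proof.* By reversal, it suffices to treat a flat $\tau$ with $Q(\tau,\cdot)=0$. Then $\beta(\alpha^*\tau)=-\mu(\tau,\cdot)=0$, which is impossible in Case 2.

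In Case 1, apply Lemma 6 with $\theta=\tau$, $H_*=0$, and $\zeta$ the fibre vector $-\kappa p_0$, for any $\kappa>0$. It gives $\operatorname{dist}(p_0+se_\tau,I(x_0))=o(s^2)$. With Lemma 5, this makes $z_0$ exceptional. ∎

### 5.3. Case 1

We need one estimate on higher derivatives.

**Lemma 9.** *Fix $\kappa>0$. Let $z\in\mathcal G$ be near $z_0$, and let $\eta$ be a unit vector at angle at least $\kappa$ from $K$. If*
$$|N|+|N_\eta|+|N_{\eta\eta}|+|D_\eta|^2\le\rho^2,$$
*then $|D_{\eta\eta}|\le C\rho$.*

*Proof.* We may assume that $\rho>0$ is small. For a unit vector $\theta$ put $e=e_\theta$, $e'=-E_\eta^{\mathsf T}\theta$ and $e''=-E_{\eta\eta}^{\mathsf T}\theta$. Differentiating (5) gives
$$D_\eta(\theta,\cdot,\cdot)=N_{\eta e}+N_{e'}+O(\rho^2),$$
$$D_{\eta\eta}(\theta,\cdot,\cdot)=2N_{\eta e'}+N_{\eta\eta e}+N_{e''}+O(\rho^2).$$
Since $D_{\eta\eta}$ is a symmetric tensor, it suffices to bound the three terms of the second line on $(\theta,\theta)$.

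*First term.* If $\zeta$ is bounded and $N_\zeta=O(\rho)$, then Lemma 3(b), applied to $\eta\pm\rho\zeta$, gives $N_{\eta\zeta}=O(\rho)$. By (2) and (5), $N_e=O(\rho)$. We obtain in turn
$$N_{\eta e}=O(\rho),\qquad N_{e'}=O(\rho),\qquad N_{\eta e'}=O(\rho).$$

*Second term.* At $z_\pm=(x,p\pm\rho e)$, both $N$ and $N_\eta$ are $O(\rho^2)$. We claim that $z_\pm$ lies within $O(\rho^2)$ of $\mathcal I$.

The function $w(s)=F(x,y,t+s)-F(x,y,t)$ is nonnegative and satisfies $|w''(s)|\le C(\rho^2+|s|^2)$. For $\tau=O(\rho)$ it follows that
$$w(\tau+s)-w(\tau)-w'(\tau)s\ge-C\rho^2|s|^2.$$
Here we use the Hessian bound for $|s|\le\rho$, and $w\ge0$ for $|s|\ge\rho$.

Passing to $z_\pm$ changes $t$ by $O(\rho)$ and $y$ by $O(\rho^2)$. Now shorten $z_\pm$ radially by $C_2\rho^2$. By (3), the resulting change of $y$ increases $F_{tt}$ by at least $C^{-1}C_2\rho^2I$ on a fixed ball. For large $C_2$, (M) proves the claim.

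Lemma 3(b) now gives $N_{\eta\eta}(z_\pm)\le C\rho^2I$. By Taylor's formula, $N_{\eta\eta e}=O(\rho)$.

*Third term.* Define a vector $\nu$ by $\nu\cdot\zeta=N_\zeta(\theta,\theta)$. The bounds on $N_e$ and $N_{e'}$, which hold for every unit vector in place of $\theta$, give
$$E\nu=O(\rho),\qquad E_\eta\nu=O(\rho).$$
Also $\nu\cdot\eta=O(\rho^2)$. At $z^\sigma$ with $\sigma=\rho^2$, we can therefore choose $\xi=\pm\rho\nu+O(\rho^2)$ with $E\xi=N\theta$ and $\xi\cdot\eta=0$. Formula (7) yields
$$N_{\eta\eta}(\theta,\theta)\le C\rho^2\pm2\rho\,\theta\cdot E_{\eta\eta}\nu.$$
Hence $N_{e''}(\theta,\theta)=-\theta\cdot E_{\eta\eta}\nu=O(\rho)$. ∎

To build the barrier, assume by symmetry that $\beta$ has a kernel. Then at $z_0$ there is a fibre direction $\eta_*\notin K$ with $N_{\eta_*}=0$. Apply Lemma 3(b) at $z_0$ to $e_\tau+a\eta_*$ and let $a\to0$. This gives $Q(\tau,\theta)\le0$ for all $\tau,\theta$.

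By (2), we can fix $\varepsilon\in(0,1)$ so that $\varphi=\operatorname{tr}N-\varepsilon|D|^2\ge0$ on $\mathcal G$. Set
$$B=N+\varphi I.$$
By (11) and Lemma 8, $B_{\eta\eta}(z_0)<0$ for nonzero $\eta\in K$. Thus (8) holds near $z_0$ for $\eta$ within some angle $\kappa$ of $K$.

For the other unit directions, put $\delta=|N|+|N_\eta|$. Lemma 3(b) gives $\operatorname{tr}N_{\eta\eta}\le-|N_{\eta\eta}|+C\delta$. Lemma 9 and (2) give
$$2|D||D_{\eta\eta}|\le C\delta+|N_{\eta\eta}|+|D_\eta|^2.$$
Consequently
$$B_{\eta\eta}\le(C\delta-\varepsilon|D_\eta|^2)\,I.$$
The map $H\mapsto H+(\operatorname{tr}H)I$ is invertible, so
$$|N_\eta|\le C|B_\eta|+C|N|^{1/2}|D_\eta|.$$
Young's inequality now proves (8). The same argument applies to derivatives in $q$, so $B$ is a barrier.

### 5.4. Case 2

For $\theta\in\mathbb R^k$ and a linear form $\ell$ on $\mathbb R^k$, define
$$\Phi_{\theta,\ell}(z)=2\int_0^1(1-r)\,F_{tt}\big(x,y,t+r\ell(t)\theta\big)(\theta,\theta)\,dr.$$
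This is the smooth extension of $2s^{-2}[F(x,y,t+s\theta)-F(x,y,t)]$, evaluated at $s=\ell(t)$. So it is nonnegative on $\mathcal G$. At $z_0$ it vanishes, and its differential is $dN(\theta,\theta)$.

By (11), its second derivative along $e_\tau$ at $z_0$ is
$$h(\tau)=Q(\tau,\theta)+\tfrac23\ell(\tau)P(\tau,\theta,\theta,\theta)+\tfrac16\ell(\tau)^2P(\theta).\tag{12}$$
The corresponding form $\bar h$ for derivatives in $q$ has $Q(\theta,\tau)$ as its first term. If $P(\theta)>0$, both are minimized by the same **optimal** choice
$$\ell(\tau)=-2P(\tau,\theta,\theta,\theta)/P(\theta).$$

**Lemma 10.** *Some finite positive combination $\Phi$ of the functions $\Phi_{\theta,\ell}$ has both $h$ and $\bar h$ negative definite.*

*Proof.* Write $H_1=\alpha(p_0^\sharp)>0$.

**(a) Suppose $P$ is positive definite.** Let $\theta$ minimize $P/24-H_1/2$. Then $\theta\ne0$ and $P(\theta,\theta,\theta,\cdot)=6H_1\theta$. Put $b=H_1(\theta,\theta)=P(\theta)/6$.

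For $\kappa>0$, apply Lemma 6 with
$$H_*=-H_1,\qquad H=\tfrac12\mu(\theta,\cdot)-(1-\kappa)H_1.$$
The matrices $N^{(r)}$ are nonnegative for every $\kappa>0$, so they are in fact positive definite. Taking $r=0$ and $\kappa\to0$ gives $\mu(\theta,\cdot)\ge2H_1$. Lemma 6 in the coordinates $(y,q)$ likewise gives $\mu(\cdot,\theta)\ge2H_1$.

Since $p_0^\sharp\cdot e_\theta(z_0)=0$, (MTW) makes $r\mapsto A(z(\varepsilon,r))(p_0^\sharp,p_0^\sharp)$ convex. Also $Ep_0^\sharp=\varepsilon rH_1\theta+O(\varepsilon^2)$ at $z(\varepsilon,r)$. Letting $\varepsilon\to0$ in (6), we see that
$$\chi(r)=r^2\,(H_1\theta)\cdot(N^{(r)})^{-1}H_1\theta$$
is convex.

We have $N^{(1)}\theta=(2+\kappa)H_1\theta$, so $\chi(0)=0$ and $\chi(1)=b/(2+\kappa)$. For $0<r<1$, Cauchy–Schwarz and convexity give
$$\frac{r^2b^2}{N^{(r)}(\theta,\theta)}\le\chi(r)\le\frac{rb}{2+\kappa}.$$
Since $N^{(r)}=(1-r^2)H+r^2N^{(1)}$, this says that $H(\theta,\theta)\ge(2+\kappa)br/(1+r)$. Letting $r\to1$ and $\kappa\to0$ yields
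$$\mu(\theta,\theta)\ge4b=\tfrac23P(\theta).$$

There is thus a nonempty open set $\Omega$ of vectors $\theta$ satisfying
$$\mu(\theta,\cdot)>0,\qquad\mu(\cdot,\theta)>0,\qquad\mu(\theta,\theta)>\tfrac12P(\theta).$$
For $\theta\in\Omega$, take the optimal $\ell$. Write $\tau=a\theta+\tau_\perp$, with $\tau_\perp$ orthogonal to $\theta$ for the form $\mu(\cdot,\theta)$. Replacing $\ell(\tau)$ by $-3a$ in (12) cancels the mixed terms and gives
$$h(\tau)\le Q(\tau_\perp,\theta)+a^2\big(\tfrac12P(\theta)-\mu(\theta,\theta)\big).$$
By Lemma 7, the right side is nonpositive.

If $h(\tau)=0$, then $a=0$ and $\ell(\tau)=-3a=0$, so $P(\tau,\theta,\theta,\theta)=0$. For $\tau\ne0$, this polynomial in $\theta$ cannot vanish on all of $\Omega$, because $P(\tau)>0$. The same reasoning applies to $\bar h$. By compactness of the unit sphere, a finite sum over $\theta\in\Omega$ has the required property.

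**(b) Suppose $P(\theta)=0$ for some $\theta\ne0$.** Since $P\ge0$, the form $\Pi=P(\theta,\theta,\cdot,\cdot)$ is nonnegative and $\Pi\theta=0$. Put $m=\mu(\cdot,\theta)$ and $\bar m=\mu(\theta,\cdot)$. Lemma 6 with $H_*=0$ and $r=0$, applied in both coordinate systems, gives $m,\bar m\ge0$. Both forms are nonzero, because $\alpha$ and $\beta$ are injective.

Let $H=m+\kappa H_1$ with $\kappa>0$, and decompose $\tau=a\theta+\tau_\perp$ orthogonally for $H$. Lemma 7 gives
$$\Pi(\tau,\tau)=\Pi(\tau_\perp,\tau_\perp)\le m(\tau_\perp,\tau_\perp)\le H(\tau,\tau).$$
Hence $\Pi\le m$. Similarly $\Pi\le\bar m$.

We claim that some limit of pairs $(h,\bar h)$ from positive combinations satisfies
$$h\le-m/k,\qquad\bar h\le-\bar m/k.\tag{13}$$
If $\Pi=0$, use $\Phi_{\theta,0}$. Otherwise take $\lambda$ with $\Pi(\lambda,\lambda)=1$, and use $\theta+\varepsilon\lambda$ with the optimal $\ell$. As $\varepsilon\to0$,
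$$h\to\Pi-m-\Pi(\lambda,\cdot)^2,\qquad\bar h\to\Pi-\bar m-\Pi(\lambda,\cdot)^2.$$
Average over a $\Pi$-orthonormal family of $j=\operatorname{rank}\Pi$ vectors $\lambda$. The first form becomes $(1-1/j)\Pi-m\le-m/j$, and similarly for the second. This proves (13).

It remains to treat the kernels of $m$ and $\bar m$. Let $\tau\in\ker m$ and let $m\theta'\ne0$. For $H=m+\kappa H_1$, there is $\tau_\kappa=\tau+O(\kappa)$ with $H(\tau_\kappa,\theta')=0$. Lemma 7 gives $Q(\tau,\theta')\le0$ in the limit. By density, this holds for every $\theta'$.

For a unit vector $\theta'$, choose $\ell=-\varepsilon P(\cdot,\theta',\theta',\theta')$ with $\varepsilon>0$ small. Then, on $\ker m$,
$$h(\tau)\le Q(\tau,\theta')-\tfrac\varepsilon3P(\tau,\theta',\theta',\theta')^2\le0.$$
By Lemma 8, each nonzero $\tau\in\ker m$ has $h(\tau)<0$ for some $\theta'$. The same holds for $\bar h$ on $\ker\bar m$.

A finite sum is therefore negative definite on these two kernels. Adding a large multiple of (13) makes both forms negative definite on $\mathbb R^k$. This is an open condition, so the limit in (13) may be replaced by an approximating combination. ∎

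Take $\Phi$ from Lemma 10 and set $B=N+C_3\Phi I$. For large $C_3$, we have $B_{\eta\eta}(z_0)<0$ for nonzero $\eta\in K$.

For $\eta\notin K$, injectivity of $\beta$ gives $N_\eta(z_0)\ne0$. At $z_0$ we have $B_\eta=N_\eta+\operatorname{tr}(SN_\eta)I$ for some fixed matrix $S\ge0$, so $B_\eta(z_0)\ne0$ as well. Compactness of the unit sphere gives (8) near $z_0$. The same holds for derivatives in $q$, so $B$ is a barrier.

Both cases contradict Lemma 4. This completes the proof of Proposition 2. ∎

## 6. Proof of Theorem A

### Second derivatives

Consider classical solutions with $\|\log f_i\|_{C^2}$ bounded. By Proposition 2, their graphs lie in a compact set near which $A$ and $J^{\pm1}$ extend smoothly, through local inverses of the exponential map. Since $\bar W=J^{\mathsf T}W^{-1}J$, the quantity $G$ is comparable to $1+\operatorname{tr}W+\operatorname{tr}W^{-1}$.

We follow the computation of Trudinger and Wang [TW], with (1) as a global barrier. In coordinates, the equation is
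$$\log\det W=\mathcal B(x,du),\qquad W_{ij}=u_{ij}-a_{ij}(x,du),$$
with $a$ and $\mathcal B$ bounded in $C^2$. The matrix $a$ differs from $A$ by a term linear in $p$. The linearized operator is
$$L=W^{ij}(\partial_{ij}-a_{ij,p_l}\partial_l)-\mathcal B_{p_l}\partial_l.$$

Let $\lambda$ be the largest eigenvalue of $W$, and consider a maximum point of $\log\lambda+\omega c$ on $\Sigma$, where $\omega$ is a large constant. We may assume $\lambda\ge1$ there. Choose normal coordinates in which $W$ is diagonal at this point and $W_{11}=\lambda$.

Differentiate the equation twice, and use $u_{l1}=\lambda\delta_{l1}+O(1)$. With commas on $W$ denoting total derivatives, this gives
$$Lu_{11}\ge\sum_{i,j}W^{ii}W^{jj}W_{ij,1}^2+\lambda^2\sum_iW^{ii}a_{ii,p_1p_1}-C\lambda G.$$
In the second sum, the terms with $i>1$ are nonnegative by (MTW), and the term $i=1$ contributes $O(\lambda)$. Lemma 1 gives $L(a_{11}(x,du))=O(G)$. Therefore
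$$L\log W_{11}\ge\frac1{\lambda^2}\sum_{i>1}W^{ii}\big(2W_{1i,1}^2-W_{11,i}^2\big)-CG\ge-CG,$$
where the last step uses $W_{11,i}=W_{1i,1}+O(\lambda)$.

The function $\log(W_{11}/g_{11})+\omega c$ also has a local maximum at the chosen point. By (1),
$$0\ge-CG+\omega(G-C).$$
For large $\omega$, this bounds $\lambda$ at the maximum point, and hence everywhere.

Since $\det W$ is bounded below, the equation is uniformly elliptic. The Evans–Krylov theorem and Schauder estimates then bound all derivatives of $u$ in terms of the data.

### Distance from the cut locus

Let $u$ be a $C^2$ limit of classical solutions with these bounds, and let $T=\exp\nabla u$. Each $x$ minimizes $u+c(\cdot,Tx)$. By (F), $\nabla u(x)$ is the only minimizing vector from $x$ to $Tx$. It is nonconjugate by Proposition 2, so it lies in $I(x)$. By compactness, all the graphs lie in a fixed compact subset of $\mathcal I$.

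### Existence

Consider the set of $s\in[0,1]$ for which there is a classical solution carrying $f_0$ to $(1-s)f_0+sf_1$. It contains $0$, with $u=0$.

The set is open by the implicit function theorem and elliptic regularity. Indeed, for $0<\gamma<1$, the map $\varphi\mapsto\operatorname{div}(f_0W^{-1}\nabla\varphi)$ is an isomorphism from $C^{2,\gamma}/\mathbb R$ onto the mean-zero functions in $C^\gamma$.

The set is closed by the estimates above. A limit map is smooth, has positive Jacobian, and is homotopic to the identity. It is therefore a one-sheeted covering, that is, a diffeomorphism.

Hence a classical solution exists at $s=1$. Its map is the optimal map, by uniqueness [Mc]. ∎

## References

[CE] D. Cordero-Erausquin, *Sur le transport de mesures périodiques*, C. R. Acad. Sci. Paris 329 (1999).

[D] Ph. Delanoë, *On the smoothness of the potential function in Riemannian optimal transport*, Comm. Anal. Geom. 23 (2015).

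[FKM] A. Figalli, Y.-H. Kim, R. J. McCann, *Regularity of optimal transport maps on multiple products of spheres*, J. Eur. Math. Soc. 15 (2013).

[FRV] A. Figalli, L. Rifford, C. Villani, *Necessary and sufficient conditions for continuity of optimal transport maps on Riemannian manifolds*, Tohoku Math. J. 63 (2011).

[GY] Y. Ge, J. Ye, *Regularity of optimal transport maps on locally nearly spherical manifolds*, Ann. Fac. Sci. Toulouse Math. 30 (2021).

[KM] Y.-H. Kim, R. J. McCann, *Towards the smoothness of optimal maps on Riemannian submersions and Riemannian products (of round spheres in particular)*, J. Reine Angew. Math. 664 (2012).

[KMW] Y.-H. Kim, R. J. McCann, M. Warren, *Pseudo-Riemannian geometry calibrates optimal transportation*, Math. Res. Lett. 17 (2010).

[L1] G. Loeper, *On the regularity of solutions of optimal transportation problems*, Acta Math. 202 (2009).

[L2] G. Loeper, *Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna*, Arch. Ration. Mech. Anal. 199 (2011).

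[LV] G. Loeper, C. Villani, *Regularity of optimal transport in curved geometry: the nonfocal case*, Duke Math. J. 151 (2010).

[Mc] R. J. McCann, *Polar factorization of maps on Riemannian manifolds*, Geom. Funct. Anal. 11 (2001).

[MTW] X.-N. Ma, N. S. Trudinger, X.-J. Wang, *Regularity of potential functions of the optimal transportation problem*, Arch. Ration. Mech. Anal. 177 (2005).

[N] D. Nguyen, *Families of costs with zero and nonnegative MTW tensor in optimal transport and the c-divergences*, arXiv:2401.00953.

[O1] OpenAI, *Global Support and Convex Injectivity Domains under Weak MTW*, preprint (September 2026), github.com/openai/math.

[O2] OpenAI, *Uniform Bi-Hölder Transport from Weak MTW*, preprint (September 2026), github.com/openai/math.

[TW] N. S. Trudinger, X.-J. Wang, *On the second boundary value problem for Monge–Ampère type equations and optimal transportation*, Ann. Sc. Norm. Super. Pisa 8 (2009).

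[V] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
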